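\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title[Fractional parts of quadratic forms]{Sharp exponents for small fractional parts of real quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how close to an integer a real quadratic form in $n\ge 2$ variables must come at a non-zero integer point of size at most $N$. The answer is $N^{-\min(n,4)/2+\varepsilon}$, and the exponent is best possible for every $n\geq 2$. In particular, four variables suffice for the exponent $2$, which earlier work approached only as $n\to\infty$. The proof rests on an inverse theorem for Weyl sums at many multiples of a quadratic form, which we obtain from a larger sieve in several dimensions valid for all moduli.
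\end{abstract}

\maketitle

\section{Introduction}
Let $\|t\|$ be the distance from $t\in\R$ to the nearest integer. The problem of small fractional parts of quadratic forms asks for the exponents $\theta$ such that
\begin{equation}\label{problem}
\min_{x\in\Z^n,\ 0<|x|_\infty\le N}\|Q(x)\|\le C_{n,\varepsilon}N^{-\theta+\varepsilon}
\end{equation}
for all $\varepsilon>0$, all $N\ge1$ and all real quadratic forms $Q$ in $n$ variables. For $n=1$, Heilbronn (\cite{He48}) obtained $\theta=1/2$ and Zaharescu (\cite{Za95}) improved this to $4/7$. Danicic (\cite{Da58}) proved (\ref{problem}) with $\theta=n/(n+1)$. Schinzel, Schlickewei and Schmidt (\cite{SSS80}) found exponents which tend to $2$ as $n\to\infty$, and Baker and Harman (\cite{BH82}) improved them. An account of this work is given in \cite[Chapter 9]{Ba86}. No exponent above $2$ is possible, and the exponents in these papers are below $2$ for every $n$. The problem has been open even for diagonal forms. For these, Cook (\cite{Co72}) obtained $\theta=1$ in two variables, while the exponent recorded in \cite{Ba16} for three variables is $9/8$.

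When the coefficients of $Q$ have a common denominator $q$, the problem concerns small non-zero solutions of a quadratic congruence modulo $q$. Solutions of size $O(q^{2/3})$ exist in three variables (\cite{SSS80}). Heath-Brown (\cite{HB91}) obtained size $O(q^{13/21+\varepsilon})$ in four variables and $O(q^{1/2+3/n^2+\varepsilon})$ in an even number $n$ of variables. The expected bound for $n\ge4$ is $O(q^{1/2+\varepsilon})$, and he proved it for $q$ with at most two prime factors (see \cite{HB85}, \cite{HB91} and the introduction of \cite{HB16}). Our aim is to find the best exponent in (\ref{problem}), for arbitrary real coefficients, in every dimension $n\ge2$.

We first fix some notation. A \emph{lattice} is a discrete subgroup of a real vector space. A \emph{body} in such a space is a compact convex set with non-empty interior which is symmetric about the origin, and $|x|_K$ is the norm whose unit ball is the body $K$. A quadratic form is \emph{integral} on a lattice if its values on the lattice are integers. A subspace of $\R^n$ is \emph{rational} if it is spanned by integer vectors. For a finite set $S$ we write $|S|$ for its cardinality, $|S/U|$ for the number of cosets of $U$ which meet $S$, and $S^{(j)}$ for the $j$-fold sumset $S+\cdots+S$. We put $e(t)=e^{2\pi it}$. The constants implied by $\ll$, $\gg$, $\asymp$ and $O$ may depend on the small parameters $\varepsilon,\kappa,\eta$, but never on a form, a lattice or a body.

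\subsection{Statement of the main result}
Put $\theta_n=\min(n,4)/2$.

\begin{theorem}\label{mainThm}
Let $\varepsilon>0$ and $N\ge1$. For every real quadratic form $Q$ in $n$ variables there is $x\in\Z^n$ with
\[0<|x|_\infty\le N\quad\mbox{and}\quad \|Q(x)\|\ll N^{-\theta_n+\varepsilon}.\]
For each $n\ge2$ the statement fails if $\theta_n$ is replaced by a larger number.
\end{theorem}

Thus the optimal exponent is $1$ for binary forms, $3/2$ for ternary forms, and $2$ for four or more variables. The new cases are those with $n\ge3$. For $n=1$ we only recover Heilbronn's exponent, and we make no claim of sharpness. The upper bound comes from the following analog of Minkowski's convex body theorem.

\begin{theorem}\label{convex}
For each $\varepsilon>0$ there is a constant $C_\varepsilon$ with the following property. Let $1\le n\le4$ and $H\ge1$, and let $K\subset\R^n$ be a body with $|K\cap\Z^n|\ge C_\varepsilon H^{2+\varepsilon}$. Then for every real quadratic form $Q$ there is a non-zero $x\in K\cap\Z^n$ with $\|Q(x)\|<1/H$.
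\end{theorem}

\begin{remark}
Applying Theorem \ref{convex} to $Q/q$ with $H=q$ gives the bound $O(q^{1/2+\varepsilon})$ for congruences in four or more variables, for every modulus. This special case is one step of our proof (Theorem \ref{congruence}). We need it for bodies of arbitrary shape, even when the body in Theorem \ref{convex} is a cube.
\end{remark}

\begin{remark}
The argument draws on several earlier ideas. Passing to sublattices on which a congruence holds identically is the method of \cite{SSS80}. The self-dual lattice attached to a quadratic Weyl sum goes back to Davenport (\cite{Dav58}), and is used systematically in \cite{BGHM22}. Theorem \ref{sieve} combines Gallagher's larger sieve (\cite{Ga71}) with the determinant method of Bombieri and Pila (\cite{BP89}) in the $p$-adic form of Heath-Brown (\cite{HB02}). Related sieves in higher dimensions are due to Walsh (\cite{Wa14}) and Letendre (\cite{Le18}). Lemma \ref{zero} is a known zero estimate (\cite{Ma81}, \cite{Ph86}). The extraction of a common divisor in Section \ref{choice} is a very simple instance of the kind of optimization used in \cite{KM20}.
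\end{remark}

\subsection{Outline of this paper}
Section \ref{necessary} contains the examples which show that $\theta_n$ cannot be increased. In Section \ref{classical} we collect what we need about lattices and Gauss sums. In Section \ref{overview} we state an inverse theorem for Weyl sums, Theorem \ref{inverse}, and deduce Theorems \ref{mainThm} and \ref{convex} from it. In Section \ref{multiples} we bound the number of points of a progression which are divisible by $a$, for all but a few integers $a$. This bound is the main tool in Section \ref{last}, where Theorem \ref{inverse} is proved.

\section{Necessary conditions on the exponent}\label{necessary}
The following examples are known. The ternary one is due to Heath-Brown (\cite[Theorem 3]{HB85}).

\begin{theorem}\label{examples}
For $n\ge2$ and $N\ge1$ there is a real quadratic form $Q$ in $n$ variables such that $\|Q(x)\|\gg_n N^{-\theta_n}$ for all $x\in\Z^n$ with $0<|x|_\infty\le N$.
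\end{theorem}

\begin{proof}
For $n\ge4$ take $Q=(x_1^2+\cdots+x_n^2)/(2nN^2)$. Its values at the points in question lie in $[1/(2nN^2),1/2]$.

For $n=2$ take a prime $p\in(2N,4N]$, a quadratic non-residue $r$ modulo $p$, and $Q=(x_1^2-rx_2^2)/p$. The numerator is divisible by $p$ only if $p$ divides both $x_1$ and $x_2$. Hence $\|Q(x)\|\ge1/p$.

For $n=3$ put $b=\lfloor\sqrt N\rfloor+1$. Take a prime $p\in((b+1)N,2(b+1)N]$, a non-residue $r$, and
\[Q=\big((x_1-bx_2)^2-r(x_2-bx_3)^2\big)/p.\]
If $|x|_\infty\le N$ and $Q(x)\in\Z$, then $x_1-bx_2$ and $x_2-bx_3$ are multiples of $p$ of absolute value less than $p$. They therefore vanish, so $x_1=b^2x_3$. Since $b^2>N$, this forces $x=0$. Hence $\|Q(x)\|\ge1/p\gg N^{-3/2}$ for $x\neq0$.
\end{proof}

\section{Results from the geometry of numbers and Gauss sums}\label{classical}
The first lemma summarizes Minkowski's second theorem and Mahler's theorems on bases and on polar bodies (see \cite[Chapters V and VIII]{Ca59}).

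\begin{lemma}\label{minkowski}
Let $L$ be a lattice of rank $d\le8$, let $K$ be a body in its span, and let $\lambda_1\le\cdots\le\lambda_d$ be the successive minima. Then $\lambda_1\cdots\lambda_d\vol(K)\asymp\det L$. The minima $\lambda_i^*$ of the dual lattice in the dual norm satisfy $\lambda_i\lambda^*_{d+1-i}\asymp1$. Moreover, $L$ has a basis $b_1,\ldots,b_d$, which we call reduced, such that
\[|b_1|_K\le\cdots\le|b_d|_K,\qquad |b_i|_K\asymp\lambda_i,\qquad \Big|\sum x_ib_i\Big|_K\asymp\max_i|x_i|\,|b_i|_K\quad(x_i\in\R).\]
\end{lemma}

We shall use the following consequences. For $t>0$,
\begin{equation}\label{count}
|tK\cap L|\asymp\prod_{i=1}^d\max(1,t/\lambda_i).
\end{equation}
In particular, $|tK\cap L|\gg t^d|K\cap L|$ for $t\le1$, and $|K\cap L|\ll\vol(K)/\det L$ if $K\cap L$ spans the space. A coset of a subgroup $L'\subset L$ has at most $|2K\cap L'|\ll|K\cap L'|$ points in $K$. Thus
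\begin{equation}\label{index}
|K\cap L'|\gg|K\cap L|/[L:L'].
\end{equation}
Finally, put $N_i=1/(d|b_i|_K)$ and let $m$ be the number of $i$ with $N_i\ge1$. Then
\begin{equation}\label{box}
\Big\{\sum_{i\le m}x_ib_i:|x_i|\le N_i\Big\}\subset K\quad\mbox{and}\quad N_1\cdots N_m\gg|K\cap L|.
\end{equation}

Let $Q$ be integral on a lattice $L$ of rank at most $4$. We call a prime $p$ \emph{elliptic} if $L$ has rank $4$, $p$ is odd, and the form induced on $L/pL$ is non-degenerate with non-square determinant.

\begin{lemma}\label{local}
If $p$ is not elliptic, then $p\mid Q$ on a sublattice $L_p$ whose index divides $p^2$, except that for $p=2$ and rank $4$ we allow the index $16$. If $d$ is a product of distinct elliptic primes, then every sublattice of rank $4$ on which $d\mid Q$ has index at least $d^3$, and
\begin{equation}\label{gauss}
\sum_{x\in L/dL}e(bQ(x)/d)=\mu(d)d^2\quad\mbox{for}\quad(b,d)=1.
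\end{equation}
\end{lemma}

\begin{proof}
For the first part we need a subspace of $L/pL$ of codimension at most $2$ on which $Q$ vanishes. In rank at most $2$ take the zero subspace. In rank $3$ take the line through a non-trivial zero, which exists by Chevalley's theorem. In rank $4$ with $p=2$ we take $L_2=2L$. Now let the rank be $4$ and $p$ be odd. If the form is degenerate, take the span of a non-zero vector in the radical and a non-trivial zero in a complementary $3$-space. If it is non-degenerate with square determinant, it is a sum of two hyperbolic planes, and so vanishes on a plane.

Conversely, a non-degenerate quaternary form which vanishes on a plane is a sum of two hyperbolic planes and has square determinant. Hence, for elliptic $p$, a sublattice on which $p\mid Q$ has image of dimension at most $1$ in $L/pL$, and its index is divisible by $p^3$.

By the Chinese remainder theorem it is enough to prove (\ref{gauss}) for $d=p$. Diagonalize $Q$ as $\sum c_ix_i^2$ modulo $p$. The sum equals $\big(\frac{b^4c_1c_2c_3c_4}{p}\big)G^4$, where $G$ is the quadratic Gauss sum and $G^4=p^2$ (see \cite{LN97}). This is $-p^2$.
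\end{proof}

\begin{remark}
The sum (\ref{gauss}) does not depend on $b$, because the quadratic character occurs to an even power. This feature of even dimensions is used for congruences in \cite{HB85}, and for the Fourier transform of spheres over finite fields in \cite{IK10}.
\end{remark}

The next statement is essentially the ternary result of \cite{SSS80}.

\begin{corollary}\label{ternary}
There is an absolute constant $C_0$ such that, if $Q$ is integral on a lattice $L$ of rank at most $3$ and $|K\cap L|\ge C_0q^2$, then $q\mid Q(x)$ for some non-zero $x\in K\cap L$.
\end{corollary}

\begin{proof}
Write $q=r^2q_0$ with $q_0$ square-free. We have $q\mid Q$ on $r\bigcap_{p\mid q_0}L_p$, which has index at most $r^3q_0^2\le q^2$. Now apply (\ref{index}).
\end{proof}

\begin{lemma}\label{kernel}
Let $F$ be a quadratic form which is integral on a lattice $L$ of rank at most $4$. Suppose that $|F|\le R$ on a body $K$, where $R\ge1$. Then $F$ vanishes on a subgroup $L'\subset L$ with $|K\cap L'|\gg|K\cap L|/R^2$.
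\end{lemma}

\begin{proof}
After intersecting $K$ and $L$ with the span of $K\cap L$, we may assume that $K\cap L$ spans the space. The bilinear form $\beta(x,y)=F(x+y)-F(x)-F(y)$ is integer-valued on $L$, and $|\beta|\le4R$ on $K\times K$. Let $L'$ be the intersection of $L$ with the radical of $\beta$. Then $F$ vanishes on $L'$, and $\beta$ is non-degenerate on $L/L'$. Let $\lambda_1,\ldots,\lambda_s\le1$ be the minima of $L/L'$ with respect to the image of $K$, attained at independent vectors $v_1,\ldots,v_s$. Then
\[1\le|\det(\beta(v_i,v_j))|\ll R^s(\lambda_1\cdots\lambda_s)^2.\]
By (\ref{count}), $K$ meets $O(R^{s/2})=O(R^2)$ cosets of $L'$ in $L$. Each of them has $O(|K\cap L'|)$ points in $K$.
\end{proof}

\section{Overview of the proof of Theorem \ref{mainThm}}\label{overview}
In this section we reduce Theorems \ref{mainThm} and \ref{convex} to one statement about Weyl sums. Fix a smooth even function $\psi:\R\to[0,1]$ supported in $(-1,1)$ with $\psi(0)=1$. Given $1\le n\le4$ and $N_1,\ldots,N_n\ge1$, put
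\begin{equation}\label{setting}
K=\prod_{i=1}^n[-N_i,N_i],\qquad V=\prod_{i=1}^nN_i,\qquad w(x)=\prod_{i=1}^n\psi(x_i/N_i).
\end{equation}
For a real quadratic form $F$ let $\Theta(F)=\sum_{x\in\Z^n}w(x)e(F(x))$. Note that $|\Theta(F)|\le\Theta(0)\asymp V$.

\begin{theorem}\label{inverse}
Let $0<\eta\le1/100$, and let $V$ be sufficiently large in terms of $\eta$. Suppose that $Q$ is a real quadratic form and that $A\subset[1,V]$ is a set of integers with
\[\sum_{a\in A}|\Theta(aQ)|\ge V^{1-\eta}.\]
Then there are positive integers $g,J$ with $gJ\in A$, a lattice $L\subset\Z^n$, a body $K'\subset K$ in the span of $L$, and a quadratic form $Q_0$ integral on $L$, such that
\[|gQ-Q_0|\le\frac1J\ \mbox{ on }K'\qquad\mbox{and}\qquad|K'\cap L|\ge\frac{V^{1-12\eta}}{J^2}.\]
\end{theorem}

The lattice $L$ may have any rank, including zero. The theorem is proved in Section \ref{last}, and we assume it for the rest of this section. We may suppose that $0<\varepsilon\le1$, and we define $\kappa$ and $\eta$ by
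\[\frac1{2+\varepsilon}=\frac12-\kappa,\qquad\eta=\frac\kappa{20}.\]

\subsection{Forms with rational coefficients}
\begin{theorem}\label{congruence}
For each $\varepsilon>0$ there is a constant $C$ such that, if $Q$ is integral on a lattice $L$ of rank at most $4$ and $K$ is a body with $|K\cap L|\ge Cq^{2+\varepsilon}$, then $q\mid Q(x)$ for some non-zero $x\in K\cap L$.
\end{theorem}

\begin{proof}
By Corollary \ref{ternary} we may assume that the rank is $4$. Write $q=r^2q_0$ with $q_0$ square-free, and let $q_1$ be the product of the elliptic primes dividing $q_0$. The lattice $L_1=\bigcap_{p\mid q_0/q_1}L_p$ has index $O((q_0/q_1)^2)$. This index is prime to $q_1$, so the primes dividing $q_1$ remain elliptic for $L_1$. By (\ref{count}) and (\ref{index}),
\[|r^{-1}K\cap L_1|\gg(q_1/q)^2|K\cap L|\ge Cq_1^{2+\varepsilon}.\]
If $y\in r^{-1}K\cap L_1$ and $q_1\mid Q(y)$, then $q\mid Q(ry)$. We may therefore assume that $q$ is a product of distinct elliptic primes.

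Next we replace $K$ by the box in (\ref{box}). If $m\le3$, Corollary \ref{ternary} finishes the proof. So we may assume that $L=\Z^4$ and that we are in the setting (\ref{setting}), with $N_1\ge\cdots\ge N_4$, with $V$ as large as we please, and with $q\le V^{1/2-\kappa}$.

Suppose that there is no solution. Corollary \ref{ternary} gives $N_1N_2N_3<C_0q^2$, so $N_4\gg V^{2\kappa}$. By orthogonality,
\begin{equation}\label{orth}
\sum_{a=1}^q\Theta(aQ/q)=q\,w(0)=q.
\end{equation}
Write $a/q=b/d$ in lowest terms, and let $A$ be the set of $1\le a\le q$ for which $d>V^\kappa$. For $a\notin A$ we have $N_i/d\gg V^\kappa$ for all $i$. Poisson summation then shows that the sum of $w$ over any residue class modulo $d$ is $\gamma Vd^{-4}+O(V^{-10})$, where $\gamma=(\int\psi)^4$. By (\ref{gauss}), the terms of (\ref{orth}) with $a\notin A$ add up to
\[\gamma V\sum_{d\mid q,\ d\le V^\kappa}\frac{\mu(d)\varphi(d)}{d^2}+O(1).\]
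The sum over all $d\mid q$ equals $\prod_{p\mid q}(1-(p-1)/p^2)\ge\varphi(q)/q\gg1/\log V$. The divisors $d>V^\kappa$ contribute $O(V^{-\kappa/2})$ to it, by the divisor bound. It follows from (\ref{orth}) that
\[\sum_{a\in A}|\Theta(aQ/q)|\gg V/\log V.\]

Apply Theorem \ref{inverse} to $Q/q$, and let $g,J,L,K',Q_0$ now denote the objects which it provides. Put $f=(g,q)$ and $d=q/f$. Since $gJ\in A$, we have $d>V^\kappa$ and $J\le q/g\le d$. The form
\[F=(g/f)Q-dQ_0=d\,(gQ/q-Q_0)\]
is integral on $L$, and $|F|\le d/J$ on $K'$. By Lemma \ref{kernel} it vanishes on a lattice $L'\subset L$ with
\begin{equation}\label{manypoints}
|K\cap L'|\gg V^{1-12\eta}/d^2.
\end{equation}
We may assume that $L'$ is generated by $K\cap L'$. As $(g/f,d)=1$, we have $d\mid Q$ on $L'$.

If $L'$ has rank $4$, then Lemma \ref{local} gives $|K\cap L'|\ll V/d^3$. With (\ref{manypoints}) this yields $d\ll V^{12\eta}$, contrary to $d>V^{20\eta}$. Hence $L'$ has rank at most $3$. By (\ref{manypoints}),
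\[|K\cap L'|\gg f^2V^{1-12\eta}/q^2\ge f^2V^\kappa.\]
Corollary \ref{ternary} gives a non-zero $x\in K\cap L'$ with $f\mid Q(x)$. Since $q=df$ is square-free, $q\mid Q(x)$. This contradiction proves the theorem.
\end{proof}

\subsection{Forms with real coefficients}
\begin{proof}[Proof of Theorem \ref{convex}]
By (\ref{box}) we may work in the setting (\ref{setting}), with $V$ as large as we please and $H\le V^{1/2-\kappa}$. Suppose that there is no solution. The function
\[\Psi(t)=\sum_{l\in\Z}\psi(H(t+l))=\frac1H\sum_{a\in\Z}\widehat\psi(a/H)e(at)\]
vanishes unless $\|t\|<1/H$, and $\Psi(0)=1$. Hence $\sum_xw(x)\Psi(Q(x))=1$, that is,
\[\sum_{a\in\Z}\widehat\psi(a/H)\Theta(aQ)=H.\]
Put $H'=HV^\eta\le V$. The term $a=0$ is $\gg V$. The terms with $|a|>H'$ contribute $O(1)$, by the rapid decay of $\widehat\psi$. Since $|\Theta(-aQ)|=|\Theta(aQ)|$, we obtain
\[\sum_{1\le a\le H'}|\Theta(aQ)|\gg V.\]

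Let $g,J,L,K',Q_0$ be given by Theorem \ref{inverse}, and put $t=(gJ/H')^{1/2}\le1$. On $tK'$ we have
\begin{equation}\label{close}
|Q-Q_0/g|\le\frac{t^2}{gJ}=\frac1{H'}<\frac1H.
\end{equation}
Since the rank of $L$ is at most $4$ and $g\le V$,
\[|tK'\cap L|\gg t^4\,\frac{V^{1-12\eta}}{J^2}=\frac{g^2V^{1-14\eta}}{H^2}\ge g^2V^\kappa\ge g^{2+\kappa/2}V^{\kappa/2}.\]
For large $V$, Theorem \ref{congruence} with $\kappa/2$ in place of $\varepsilon$ gives a non-zero $x\in tK'\cap L$ with $g\mid Q_0(x)$. By (\ref{close}), $\|Q(x)\|<1/H$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainThm}]
Setting all variables after the fourth equal to zero, we may assume that $n\le4$ in the upper bound. We may also assume that $N$ is large. Apply Theorem \ref{convex} with $K=[-N,N]^n$ and $H=(N^n/C_\varepsilon)^{1/(2+\varepsilon)}\gg N^{n/2-\varepsilon}$. The last assertion follows from Theorem \ref{examples}.
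\end{proof}

\section{Estimating multiples in a progression}\label{multiples}
A non-zero integer of size at most $X$ has $O(X^\eta)$ divisors. Consequently, for $P\subset\Z\cap[-X,X]$, at most $O(X^\eta|P|)$ integers $a$ have a non-zero multiple in $P$. In this section we prove a version of this fact in $\Z^n$, in which $|P|$ is replaced by a quantity of the nature of $|P|^{1/n}$.

\subsection{A larger sieve for all moduli}
Let $S\subset\Z^m$ be finite. Let $h_S(j)$ be the dimension of the space of functions on $S$ given by polynomials of degree at most $j$, and define
\[\Delta(S)=\sum_{j\ge0}\big(|S|-h_S(j)\big),\qquad\Delta_a(S)=\sum_{c\in\Z^m/a\Z^m}\Delta\big(S\cap(c+a\Z^m)\big).\]
If $|S|$ monomials are linearly independent on $S$, then at most $h_S(j)$ of them have degree at most $j$. So the sum of their degrees is at least $\Delta(S)$. Equality holds when the monomials are chosen greedily in order of degree.

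The number $\Delta(S)$ is unchanged by translations and dilations. It vanishes if $|S|\le1$, and the term $j=0$ shows that $\Delta(S)\ge|S|-1$. For disjoint sets we have $\Delta(S\cup S')\ge\Delta(S)+\Delta(S')$, because $h_{S\cup S'}\le h_S+h_{S'}$. Therefore
\begin{equation}\label{basic}
\Delta_a(S)\ge|S|-|S/a\Z^m|,\qquad\Delta_a(S)\le\Delta_r(S)\quad\mbox{if } r\mid a.
\end{equation}

\begin{theorem}\label{sieve}
Let $m\le4$, $X\ge2$ and $\eta>0$. If $S\subset\Z^m$ has diameter at most $X$ in the norm $|\cdot|_\infty$, then
\[\sum_{a\ge1}\Delta_a(S)\ll X^\eta\Delta(S).\]
\end{theorem}

\begin{proof}
We first show that
\begin{equation}\label{primes}
\sum_p\Delta_p(S)\log p\le17\,\Delta(S)\log X.
\end{equation}
We may assume that $0\in S$ and $s=|S|\ge2$. Then $s\le2\Delta(S)$ and $s\le X^8$. Choose $s$ monomials which are independent on $S$ and whose degrees add up to $\Delta(S)$. Form the matrix of their values, with rows indexed by $S$, and let $\mathcal D$ be its determinant. This is a non-zero integer, and
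\[\log|\mathcal D|\le s\log s+\Delta(S)\log X\le17\,\Delta(S)\log X.\]

Fix a prime $p$, and write the part of $S$ in one residue class as $c+pT$. A monomial evaluated at $c+py$ is an integer combination of the expressions $p^{|\beta|}y^\beta$. Hence each $|T|\times|T|$ minor in the rows $c+pT$ is an integer combination of numbers
\[p^{|\beta_1|+\cdots+|\beta_{|T|}|}\det(y^{\beta_i})_{y\in T,\ i\le|T|}.\]
If such a number is non-zero, the exponent of $p$ displayed in it is at least $\Delta(T)=\Delta(c+pT)$. Laplace expansion of $\mathcal D$ along the residue classes now shows that $p^{\Delta_p(S)}$ divides $\mathcal D$. This proves (\ref{primes}).

Rescale each residue class of $S$ modulo $r$ by $1/r$, after a translation, and apply (\ref{primes}) to it. We obtain
\[\sum_p\Delta_{rp}(S)\log p\le17\,\Delta_r(S)\log X.\]
Put $z=\exp(34/\eta)$. Let $\Sigma_k$ be the sum of $\Delta_r(S)$ over all products $r$ of $k$ distinct primes greater than $z$. The last inequality gives $(k+1)\Sigma_{k+1}\le\frac\eta2(\log X)\Sigma_k$. Since $\Sigma_0=\Delta(S)$,
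\[\sum_{k\ge0}\Sigma_k\le X^{\eta/2}\Delta(S).\]

Finally, $\Delta_a(S)=0$ for $a>X$. For $a\le X$ let $r(a)$ be the product of the distinct primes greater than $z$ which divide $a$. By (\ref{basic}), $\Delta_a(S)\le\Delta_{r(a)}(S)$. The number of $a\le X$ with $r(a)=r$ is at most
\[\sum_{r(a)=r}(X/a)^{\eta/2}=X^{\eta/2}\prod_{p\le z}(1-p^{-\eta/2})^{-1}\prod_{p\mid r}(p^{\eta/2}-1)^{-1}\ll X^{\eta/2},\]
because $p^{\eta/2}>2$ for $p>z$. The theorem follows.
\end{proof}

\subsection{Application to progressions}
To use Theorem \ref{sieve} we need large sets $S$ with small $\Delta(S)$. They come from the following zero estimate (\cite{Ma81}, \cite{Ph86}), whose short proof we include.

\begin{lemma}\label{zero}
Let $P\subset\Z^m$ be a finite set containing $0$. If a non-zero polynomial $f$ of degree at most $D$ vanishes on $P^{(m)}$, then there is a rational subspace $U\ne\R^m$ with $|P/U|\le D^{m-\dim U}$.
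\end{lemma}

\begin{proof}
Put $P^{(0)}=\{0\}$, and let $Z_j$ be the set of $z\in\C^m$ such that $f(z+x)=0$ for all $x\in P^{(j)}$. Then $Z_0\supset\cdots\supset Z_m\ni0$ and $\dim Z_0\le m-1$. So $\dim Z_j=\dim Z_{j+1}=k$ for some $j<m$ and some $k<m$. Let $E$ be a $k$-dimensional irreducible component of $Z_{j+1}$. For $x\in P$ the translate $E+x$ lies in $Z_j$, and so is a $k$-dimensional component of $Z_j$. By B\'ezout's inequality there are at most $D^{m-k}$ such components. The stabilizer $G=\{z:E+z=E\}$ is an algebraic subgroup of $\C^m$, hence a linear subspace, and its dimension is at most $k$. Thus $|P/G|\le D^{m-k}$. Take $U$ to be the real span of $G\cap\Z^m$.
\end{proof}

We call a finite set $P\subset\Z^n$ \emph{$M$-regular} if $0\in P=-P$ and $P^{(5)}$ is covered by at most $M$ sets $E$ with $E-E\subset P$. This property passes to intersections with subgroups and to homomorphic images. It implies that, for any subgroup $G\subset\Z^n$ and any $z\in\Z^n$,
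\begin{equation}\label{regular}
|P^{(5)}\cap(z+G)|\le M|P\cap G|.
\end{equation}

\begin{theorem}\label{progression}
Let $n\le4$, $X\ge2$, $D\ge1$ and $\eta>0$, and let $P\subset\Z^n\cap[-X,X]^n$ be $M$-regular. Then there is a rational subspace $U\subset\R^n$ with the following properties.
\begin{enumerate}
\item[(i)] For all but $O(X^\eta D)$ positive integers $a$,
\[|P\cap a\Z^n|\le(48M^2)^4\,|P\cap U\cap a\Z^n|.\]
\item[(ii)] For every rational subspace $U'\subsetneq U$,
\[|(P\cap U)/U'|>D^{\dim U-\dim U'}.\]
\end{enumerate}
\end{theorem}

\begin{proof}
We shall show that if a rational subspace $U$ fails (ii), then there is a rational subspace $U'\subsetneq U$ such that
\begin{equation}\label{step}
|P\cap U\cap a\Z^n|\le48M^2|P\cap U'\cap a\Z^n|
\end{equation}
for all but $O(X^\eta D)$ values of $a$. The zero subspace satisfies (ii), so the theorem follows in at most four steps starting from $\R^n$.

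Choose a rational $U'\subsetneq U$ which minimizes
\[\sigma=|(P\cap U)/U'|^{1/m},\qquad m=\dim U-\dim U',\]
and which has the least dimension among the minimizers. Then $1\le\sigma\le D$. The subspace $U'$ is spanned by differences of points of $P\cap U$. Indeed, replacing $U'$ by the span of the differences which it contains leaves $|(P\cap U)/U'|$ unchanged and cannot decrease $m$. By Cramer's rule, $U'$ is therefore the kernel of an integer matrix with entries $O(X^3)$. Choosing $m$ rows which are independent on $U$, we obtain an integer linear map $\pi:\R^n\to\R^m$ whose restriction to $U$ is onto and has kernel $U'$.

The set $\bar P=\pi(P\cap U)\subset\Z^m$ is $M$-regular, and its points have size $O(X^4)$. We have $|\bar P|=\sigma^m$. By the minimality of $\sigma$, also $|\bar P/\bar U|\ge\sigma^{m-\dim\bar U}$ for every rational $\bar U\subsetneq\R^m$. Let $D_0$ be the largest integer less than $\sigma$. By Lemma \ref{zero}, the monomials of degree at most $D_0$ are linearly independent on $\bar P^{(m)}$. Hence they form a basis for the functions on some set $S\subset\bar P^{(m)}$, and
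\[|S|=\binom{D_0+m}{m}\ge\frac{|\bar P|}{24},\qquad\Delta(S)\le D|S|.\]
By (\ref{basic}) and Theorem \ref{sieve}, the latter applied with $\eta/4$,
\[\sum_{a\ge1}\big(|S|-|S/a\Z^m|\big)\ll X^\eta D|S|.\]
So $|S/a\Z^m|\ge|S|/2$ for all but $O(X^\eta D)$ values of $a$.

For such $a$, translates of $\bar P\cap a\Z^m$ by incongruent points of $S$ are disjoint subsets of $\bar P^{(5)}$. Since $|\bar P^{(5)}|\le M|\bar P|$, we obtain $|\bar P\cap a\Z^m|\le48M$. Now $\pi$ maps $P\cap U\cap a\Z^n$ into $\bar P\cap a\Z^m$, and each fiber lies in a coset of $U'\cap a\Z^n$. Thus (\ref{step}) follows from (\ref{regular}).
\end{proof}

\section{The inverse theorem}\label{last}
We now prove Theorem \ref{inverse}. We work in the setting (\ref{setting}), and $V$ is always large in terms of $\eta$.

\subsection{Weyl sums and self-dual lattices}\label{selfdual}
Let $F$ be a real quadratic form, and put $B(x,y)=F(x+y)-F(x)-F(y)$. Let $U\subset\R^n$ be a rational subspace of dimension $u$. Write $Z_U=U\cap\Z^n$, and let $Z_U^*\subset U^*$ be the dual lattice. On $U^*$ we use the norm $|\cdot|_*$ dual to the restriction of $|\cdot|_K$. For $U=\R^n$ it is $|\xi|_*=\sum N_i|\xi_i|$. Restricting a functional to a subspace does not increase its norm. For $m\in U$ we write $Bm$ for the functional $B(m,\cdot)$ on $U$.

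Given $J\ge1$, we equip the lattice $\Gamma_U=Z_U\times Z_U^*$ with the norm
\[\nu(m,k)=\max\big(J^{-1/2}|m|_K,\ J^{1/2}|Bm-k|_*\big).\]
The symplectic form $\omega((m,k),(m',k'))=k'(m)-k(m')$ identifies $\Gamma_U$ with its dual lattice. Since $B$ is symmetric,
\[\omega((m,k),(m',k'))=(Bm-k)(m')-(Bm'-k')(m).\]
It follows that
\begin{equation}\label{omega}
|\omega(v,v')|\le2\nu(v)\nu(v'),
\end{equation}
and that the norm dual to $\nu$ with respect to $\omega$ lies between $\nu$ and $2\nu$. By Lemma \ref{minkowski}, the minima of $\Gamma_U$ satisfy
\begin{equation}\label{dual}
\lambda_i\lambda_{2u+1-i}\asymp1.
\end{equation}

In the case $U=\R^n$, $J=1$, let $\alpha(F,\delta)$ be the number of $v\in\Gamma_U$ with $\nu(v)\le\delta$. Thus $\alpha(F,\delta)$ counts the integer pairs $(h,k)$ with $|h|_K\le\delta$ and $|Bh-k|_*\le\delta$.

\begin{lemma}\label{weyl}
For $0<\delta\le1$ we have $\alpha(F,\delta)\gg\delta^4|\Theta(F)|^2/V$.
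\end{lemma}

\begin{proof}
Expanding the square and applying Poisson summation in $x$, we get
\begin{align*}
|\Theta(F)|^2&\le\sum_{|h|_K\le2}\Big|\sum_{x\in\Z^n}w(x+h)w(x)e(B(h,x))\Big|\\
&\ll V\sum_{|h|_K\le2}\ \sum_{k\in\Z^n}(1+|Bh-k|_*)^{-10}.
\end{align*}
By (\ref{count}), $\alpha(F,t)\ll t^8\alpha(F,1)$ for $t\ge1$. A dyadic decomposition therefore gives $|\Theta(F)|^2\ll V\alpha(F,1)$. By (\ref{dual}) we have $\lambda_{n+1}\gg1$, so (\ref{count}) gives $\alpha(F,\delta)\gg\delta^n\alpha(F,1)\ge\delta^4\alpha(F,1)$.
\end{proof}

Let $T(F,U,J)$ be the set of $h\in Z_U$ such that $|h|_K\le1/2$ and $|Bh-k|_*\le1/(2J)$ for some $k\in Z_U^*$.

\begin{lemma}\label{approximant}
There are a lattice $L\subset\Z^n$, a body $K'\subset K$ in its span, and a quadratic form $Q_0$ integral on $L$, such that $|F-Q_0|\le1/J$ on $K'$ and $|K'\cap L|\gg|T(F,U,J)|$.
\end{lemma}

\begin{proof}
Write $T=T(F,U,J)$, and fix a suitable $k_h$ for each $h\in T$. For $h,h'\in T$ the integer $k_h(h')-k_{h'}(h)$ has absolute value at most $1/2$, so it is zero. Consequently a relation $\sum c_hh=0$ implies $\sum c_hk_h(h')=0$ for all $h'\in T$. There is therefore a symmetric bilinear form $B_0$ on the span of $T$ with $B_0(h,h')=k_h(h')$. It is integer-valued on the group $L_0$ generated by $T$.

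Let $K'$ be the convex hull of $T$. We have $|B-B_0|\le1/(4J)$ on $T\times T$, and hence on $K'\times K'$. Take $Q_0(x)=B_0(x,x)/2$ and $L=2L_0$. The lower bound for $|K'\cap L|$ follows from (\ref{index}).
\end{proof}

By Lemma \ref{approximant}, Theorem \ref{inverse} will follow once we find $g,J$ and $U$ with
\begin{equation}\label{goal}
gJ\in A\quad\mbox{and}\quad|T(gQ,U,J)|\gg V^{1-11\eta}/J^2.
\end{equation}

\subsection{Choice of $g$ and $J$}\label{choice}
The $a\in A$ with $|\Theta(aQ)|\le1/V$ contribute at most $1$ to the sum in the hypothesis. We divide the others into $O(\log^2V)$ classes according to the dyadic sizes of $a$ and of $|\Theta(aQ)|$. This gives a non-empty set $A_1\subset A$ with $\max A_1<2\min A_1$ and
\[|\Theta(aQ)|\ge V^{1-3\eta/2}/|A_1|\quad\mbox{for}\quad a\in A_1.\]
By Lemma \ref{weyl},
\begin{equation}\label{alphalarge}
\alpha(aQ,\delta)\gg\delta^4V^{1-3\eta}/|A_1|^2\quad\mbox{for}\quad a\in A_1,\ 0<\delta\le1.
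\end{equation}
When $\delta<1/2$, a pair $(h,k)$ counted by $\alpha(aQ,\delta)$ is determined by $h$, because all $N_i\ge1$.

If $|A_1|\le V^{4\eta}$, take any $g\in A_1$, $J=1$ and $U=\R^n$. Then (\ref{goal}) follows from (\ref{alphalarge}) with $\delta=1/4$.

From now on let $|A_1|>V^{4\eta}$. Choose a positive integer $g$ which maximizes $g^\eta|A_1\cap g\Z|$, and put
\[A_2=\{j\in\Z:gj\in A_1\},\qquad Y=|A_2|,\qquad J=\max A_2.\]
Then $gJ\in A$, $A_2\subset(J/2,J]$ and $Y\le J\le V$. Comparing $g$ with $1$ and with $gd$, we find that
\begin{equation}\label{spread}
Y\ge V^{-\eta}|A_1|>V^{3\eta}\qquad\mbox{and}\qquad|A_2\cap d\Z|\le d^{-\eta}Y\quad\mbox{for all }d\ge1.
\end{equation}
We use the notation of Section \ref{selfdual} with $F=gQ$ and this $J$. Let $0<c\le1/64$ be an absolute constant to be fixed below, and put
\[D=V^{-2\eta}Y,\qquad\rho=(cD)^{1/2},\qquad\delta=\rho J^{-1/2}.\]
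Then $D\geq V^\eta$, $\rho\ge1$ and $\delta\le V^{-\eta}/8$. Define
\[P=\{m\in\Z^n:\ |m|_K\le\delta J\mbox{ and }|Bm-k|_*\le\delta\mbox{ for some }k\in\Z^n\}.\]
This is the projection to the first factor of $\{v\in\Gamma_{\R^n}:\nu(v)\le\rho\}$. In a normed space of dimension at most $8$, a ball of radius $5\rho$ is covered by at most $21^8$ balls of radius $\rho/2$. So $P$ is $21^8$-regular. Also $P\subset[-V^2,V^2]^n$.

If $j\in A_2$ and $(h,k)$ is counted by $\alpha(jgQ,\delta)$, then $jh\in P$. Hence (\ref{alphalarge}) and (\ref{spread}) give
\begin{equation}\label{manymultiples}
|P\cap j\Z^n|\gg\delta^4\,\frac{V^{1-5\eta}}{Y^2}=c^2\,\frac{V^{1-9\eta}}{J^2}\quad\mbox{for}\quad j\in A_2.
\end{equation}
Let $U$ be the subspace given by Theorem \ref{progression} for $P$ and $D$, with $X=V^2$ and with $\eta/2$ in place of $\eta$. The number of exceptions in (i) is $O(V^\eta D)=O(V^{-\eta}Y)$. Thus
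\begin{equation}\label{inU}
|P\cap U\cap j\Z^n|\gg V^{1-9\eta}/J^2\quad\mbox{for at least $2Y/3$ elements }j\in A_2.
\end{equation}
If $U=\{0\}$, this already gives (\ref{goal}), since $0\in T(gQ,U,J)$. We therefore assume that $u=\dim U\ge1$.

\subsection{Structure of the set $P\cap U$}
Let $b_1,\ldots,b_{2u}$ be a reduced basis of $\Gamma_U$ for the norm $\nu$. Let $b_1,\ldots,b_s$ be those with $\nu(b_i)<1/(2\rho)$, and let $W$ be their span. Put
\[\Omega=\{v\in\Gamma_U:\nu(v)\le\rho\}.\]
Every $m\in P\cap U$ is the first component of a point of $\Omega$, as we see by restricting $k$ to $U$. The form $\omega$ is integer-valued on $\Gamma_U$, so (\ref{omega}) shows that $W$ is $\omega$-orthogonal both to itself and to $\Omega$. In particular $s\le u$.

We count the points of $\Omega$ modulo $W$. By Lemma \ref{minkowski},
\[|\Omega/W|\ll\prod_{i>s}\max\big(1,\rho/\nu(b_i)\big).\]
By (\ref{dual}), $\nu(b_i)\nu(b_{2u+1-i})\asymp1$. For $i>2u-s$ this gives $\nu(b_i)\gg\rho$, so the corresponding factor is $O(1)$. For $s<i\le2u-s$ it gives $\nu(b_i)\ll\rho$, and the product of these factors is $\asymp\rho^{2(u-s)}$. Hence
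\[|\Omega/W|\le C_1(cD)^{u-s}\]
for an absolute constant $C_1\ge1$ which does not depend on $c$. We now fix $c=\min(1/64,1/C_1)$.

Let $U'$ be the projection of $W$ to $U$. It is a rational subspace of dimension at most $s$. If $U'\ne U$, then, since $cD\ge1$,
\[|(P\cap U)/U'|\le|\Omega/W|\le C_1(cD)^{u-\dim U'}\le D^{u-\dim U'}.\]
This contradicts part (ii) of Theorem \ref{progression}. Therefore $U'=U$ and $s=u$.

It follows that $W$ is the graph of a linear map $B_1:U\to U^*$. Moreover, $W$ equals its own $\omega$-orthogonal complement, so $\Omega\subset W$. Put $L_1=\{m\in Z_U:B_1m\in Z_U^*\}$. We have shown that
\begin{equation}\label{structure}
m\in L_1\quad\mbox{and}\quad|Bm-B_1m|_*\le\delta\qquad\mbox{for all }m\in P\cap U.
\end{equation}
The first components of $b_1,\ldots,b_u$ are linearly independent vectors of $L_1$. They satisfy $|m|_K\le J^{1/2}$, so their coordinates are at most $V^2$ in absolute value. Since $\det Z_U\ge1$, the index $I=[Z_U:L_1]$ is $O(V^8)$.

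\subsection{Completion of the proof}
By (\ref{spread}) and the divisor bound, the number of $j\in A_2$ with $(j,I)>V^\eta$ is at most
\[\sum_{d\mid I,\ d>V^\eta}d^{-\eta}Y\le Y/3.\]
So we can fix $j\in A_2$ which satisfies (\ref{inU}) and has $f=(j,I)\le V^\eta$.

Let $m=jh\in P\cap U\cap j\Z^n$, so that $h\in Z_U$. Both $jh$ and $Ih$ lie in $L_1$. Hence $fh\in L_1$, and $B_1(fh)\in Z_U^*$. Using (\ref{structure}), $j>J/2$ and $f\delta\le1/8$, we obtain
\[|fh|_K\le\frac{f\delta J}{j}\le\frac14,\qquad|B(fh)-B_1(fh)|_*\le\frac{f\delta}{j}\le\frac1{4J}.\]
Thus $m\mapsto fm/j$ is an injection from $P\cap U\cap j\Z^n$ into $T(gQ,U,J)$. By (\ref{inU}) the estimate (\ref{goal}) holds. This proves Theorem \ref{inverse}, and with it Theorems \ref{mainThm} and \ref{convex}. \qed

\end{document}
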